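# The Cohen–Jones–Segal conjecture for complete intersections of index at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be any smooth complex complete intersection of dimension and Fano index at least 3, with a very general base point. We prove that the space of based holomorphic maps $\mathbb P^1\to X$ of degree $d$ approximates the double loop space of $X$ in integral homology, in a range linear in $d$. For index at least 4 the same holds for homotopy groups. The statement fails for index 2.

## 1. Introduction

Segal [Se] proved that based holomorphic maps $\mathbb P^1\to\mathbb P^n$ approximate $\Omega^2\mathbb P^n$ as the degree grows. The Cohen–Jones–Segal conjecture predicts this behaviour for Fano targets; see [CJS] and the survey [Ta, §7].

**Previous results.** The conjecture is known for flag varieties [BHMM], toric varieties [Gu], and a class of varieties with a dense orbit of a solvable group [BHM]. Its homological form was proved, for curve classes in a dense open subcone, for quintic del Pezzo surfaces by Das–Tosteson [DT] and for quartic del Pezzo surfaces by Das–Lehmann–Tanimoto–Tosteson [DLTT].

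For hypersurfaces, the closest result is due to Browning–Sawin [BS]. They treat polynomial maps to affine hypersurfaces of degree $k\ge3$ in more than $2^k(k-1)$ variables. They obtain a spectral sequence for compactly supported $\ell$-adic cohomology in a range, and leave the comparison with the double loop space as a conjecture. Among complete intersections of dimension at least 3, the Cohen–Jones–Segal conjecture was, to my knowledge, known only for projective spaces and quadrics.

**New results.** Let $X\subset\mathbb P^n$ be a smooth complete intersection of dimension $N\ge3$, defined by forms $F=(F_1,\dots,F_c)$ of degrees $k_a\ge2$. Its index is $\iota=n+1-\sum k_a$. Fix a very general point $x\in X$. Let $M_d\subset\Omega^2_dX$ be the spaces of holomorphic and of continuous maps $\mathbb P^1\to X$ of degree $d$ that send $\infty$ to $x$.

**Theorem 1.1.** *Suppose $\iota\ge3$. If $m\ge1$ and $d\ge32N^5m$, then*
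$$H_i(\Omega_d^2X,M_d;\mathbb Z)=0\qquad(i\le m).$$
*If $\iota\ge4$, the inclusion $M_d\to\Omega^2_dX$ is moreover $m$-connected.*

**Proposition 1.2.** *If $\iota=2$, then $M_d$ is disconnected for every $d\ge1$, while $\Omega_d^2X$ is connected.*

Thus the index bound is sharp. The theorem applies to every smooth hypersurface of degree at most $n-2$, for instance to every smooth cubic fourfold. I make no claim about special base points, or about homotopy groups when $\iota=3$.

**Method.** As in Kozlowski–Yamaguchi [KY], we view $M_d$ as the complement of a discriminant in a contractible space of tuples of polynomials. We resolve the discriminant by a truncated simplicial resolution [Va, Mo], and identify the limit through the values of the polynomials at points.

For toric targets the ambient space is affine and evaluation at points is linear. Here the ambient space is a singular complete intersection. We replace Alexander duality by perversity estimates, and Lagrange interpolation by Theorem 4.1, whose geometric input is proved in §3.

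## 2. Notation and standard tools

Until §6 assume $\iota\ge3$. Put $E=\mathbb C^{n+1}$, $A=\{F=0\}\subset E$ and $A^\circ=A\setminus0$. The space $A^\circ$ is $(N-1)$-connected [Ha]. Choose $v\in A^\circ$ over $x$. Set
$$\kappa=\sum(k_a-1)=N+1-\iota,\qquad \beta=2N^2-2,\qquad C=(N+1)(\beta+2).$$
Define a vector bundle $\mathcal T$ on $X$ by
$$0\to\mathcal T\to\mathcal O(1)^{n+1}\xrightarrow{dF}\bigoplus\mathcal O(k_a)\to0.\tag{1}$$
It has rank $N+1$ and determinant $\mathcal O(\iota)$. It surjects onto $T_X$ and pulls back to the tangent bundle of $A^\circ$.

Fix a countable algebraically closed field of definition of $X$. Call a point *generic* if it lies on no proper subvariety defined over this field. We take $x$ generic. All rational curves through $x$ are then free [Ko, II.3.11], so $M_e$ is smooth of pure dimension $\iota e$.

Let
$$Q_d=\{f=vz^d+a_1z^{d-1}+\dots+a_d\in E[z]:F(f)=0\}.$$
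The action $f\mapsto\lambda^df(z/\lambda)$ contracts $Q_d$ to $vz^d$. The open set of nowhere vanishing $f$ is $M_d$. Each $f\in Q_d$ is uniquely $Pg$, with $P$ monic of some degree $j$ and $g\in M_{d-j}$. Hence
$$\dim\{f:\deg P=j\}\le \iota d-(\iota-1)j\le\iota d-2j.\tag{2}$$
As $Q_d$ is defined by $d\sum k_a$ equations in $(n+1)d$ variables, it is a complete intersection of dimension $\iota d$.

### Sheaves

Unless stated otherwise, coefficients are in $\mathbf k=\mathbb F_p$, for any prime $p$. A *complex* on a variety is a bounded algebraically constructible complex, and all functors are derived. Pullbacks of a complex keep its name.

For $Z\subset Y$ locally closed, write $R\Gamma_Z(Y,\mathcal F)=R\Gamma(Z,i_Z^!\mathcal F)$. Given $\phi:Y'\to Y$ and $Z'$ open in $\phi^{-1}Z$, there is a *base change map* $\phi^*i_Z^!\mathcal F\to i_{Z'}^!\phi^*\mathcal F$. It is compatible with composition. It is an isomorphism if $\phi$ is smooth or is the projection from a product.

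A map of cochain complexes is an *$s$-equivalence* if its homotopy fibre has no cohomology in degrees $<s$.

Say that $\mathcal F$ has *depth $\ge s$* if $\mathcal F\in{}^pD^{\ge s}$ for the middle perversity. We use the following facts [BBD, §§2, 4].

* **(D1)** The constant sheaf on a smooth variety of pure dimension $s$ has depth $\ge s$. Smooth pullback of relative dimension $e$ raises a depth bound by $e$.
* **(D2)** Depth bounds are preserved by $i_Z^!$, by direct image under open embeddings, and by homotopy fibres.
* **(D3)** Restriction to the zero set of $e$ functions lowers a depth bound by at most $e$.
* **(D4)** If $\mathcal F$ has depth $\ge s$ and support of dimension $\le e$, then $H^i(Y,\mathcal F)=0$ for $i<s-e$.

A complex is *equivariant* for a torus action if its pullbacks under the action and the projection are isomorphic. Let $Y$ be a closed invariant subvariety of a representation of $\mathbb C^*$. Let $Y^+,Y^-,Y^0$ be its intersections with the subspaces of weights $\ge0$, $\le0$ and $0$.

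* **(E1)** (Contraction.) If $Z$ is the preimage in $Y^+$ or $Y^-$ of an open set $Z^0\subset Y^0$, and $\mathcal G$ is equivariant on $Z$, then $R\Gamma(Z,\mathcal G)=R\Gamma(Z^0,\mathcal G)$.
* **(E2)** (Braden.) For $\mathcal F$ equivariant on $Y$, the base change map $(i_{Y^-}^!\mathcal F)|_{Y^0}\to i_{Y^0}^!(\mathcal F|_{Y^+})$ is an isomorphism.

See [Br], and [Ri] for torsion coefficients.

## 3. Most curves are very free

The use of adjoint divisors to bound families of non-free curves follows Lehmann–Riedl–Tanimoto [LRT]. The use of normal sheaves to constrain covering subvarieties is in the spirit of Beheshti–Starr [BeS]. For general hypersurfaces of index at least 3, Jovinelly–Lehmann–Riedl [JLR] show that all proper subvarieties have smaller Fujita invariant. We need an explicit gap, a logarithmic version, and arbitrary smooth $X$.

Write $H$ for the hyperplane class and its pullbacks.

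**Lemma 3.1.** *Let $Y$ be smooth, connected and projective of positive dimension, and let $B$ be a reduced simple normal crossing divisor on $Y$. Let $g:Y\to X$ be generically finite onto its image. If there is a nonzero map $g^*\mathcal T\to\mathcal O(K_Y+B+\iota H)$, then $K_Y+B+(\iota-1)H$ is pseudo-effective.*

*Proof.* Suppose not. Choose $L$ very ample and a rational $\epsilon>0$ such that $K_Y+B+(\iota-1)H+\epsilon L$ is not pseudo-effective. Choose a small rational $\eta>0$ with $\eta B+\epsilon L$ ample. Let $H_1,\dots,H_b$ be the pullbacks of $b>n+1$ general hyperplanes. For a general effective $L_0\sim_{\mathbb Q}\eta B+\epsilon L$ with small coefficients, the divisor
$$\Delta=(1-\eta)B+\frac{\iota-1}{b}\sum H_i+L_0$$
is a klt boundary, and $K_Y+\Delta$ is not pseudo-effective.

By [BCHM, Cor. 1.3.3] there is a birational contraction $Y\dashrightarrow Y'$ to a $\mathbb Q$-factorial Mori fibre space. Here $(Y',\Delta')$ is klt and $-(K_{Y'}+\Delta')$ is relatively ample; primes denote pushforwards. Outside a closed set $W$ of codimension at least 2, $Y'$ is isomorphic to an open subset of $Y$. Let $\Phi$ be a general fibre.

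If $\Phi$ is a curve, it misses $W$. Then $K_Y\cdot\Phi\ge-2$, $H\cdot\Phi\ge1$ and $B\cdot\Phi\ge0$. Hence $(K_Y+\Delta)\cdot\Phi\ge0$, a contradiction.

Otherwise let $V\subset\Phi$ be a general complete intersection surface. The pair $(V,\Delta'|_V)$ is klt, and $V\cap W$ is finite.

No point of $V$ lies on all the $H_i'$. Indeed, $V$ has quotient singularities. On a smooth local uniformizing cover at such a point, $\Delta'|_V$ would have multiplicity at least $\iota-1\ge2$, which is impossible for a klt pair. The ratio of any linear form to the $i$-th chosen one has poles only on $H_i'$. Therefore $g$ extends to a morphism near $V$, and $H'|_V$ is the pullback of $H$.

Put $\Lambda=(K_{Y'}+B'+\iota H')|_V$, an integral $\mathbb Q$-Cartier Weil divisor class. Then
$$H-\Lambda\sim_{\mathbb Q}-(K_{Y'}+\Delta')|_V+\epsilon L'|_V.$$
This is ample, since $L'|_V$ has finite base locus and is therefore nef. Each $k_aH-\Lambda$ is ample too. Thus $H^0(V,\mathcal O(\Lambda-H))=0$, and Kawamata–Viehweg vanishing [KM, Thm. 2.70] gives $H^1(V,\mathcal O(\Lambda-k_aH))=0$. Dualizing (1), we obtain $\operatorname{Hom}(g^*\mathcal T|_V,\mathcal O(\Lambda))=0$.

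But the given map is nonzero on $V\setminus W$, and it extends over $V\cap W$ by reflexivity. This is a contradiction. ∎

**Proposition 3.2.** *For $e\ge1$ and $r\ge0$,*
$$\dim\{g\in M_e:H^1(g^*\mathcal T(-1-r))\ne0\}\le(\iota-1)e+(N+1)r+N.$$

*Proof.* Fix $r$ distinct points of $\mathbb C$. Let $W$ be a smooth irreducible locally closed subset of the locus in question, on which the values of $g$ in $A^\circ$ at these points are constant. It suffices to prove $\dim W\le(\iota-1)e+N$. We may assume $\dim W>0$.

Let $\mathcal A\to X\times\mathbb P^1$ be the bundle of nonzero vectors in $\mathcal O(-1)\boxtimes\mathcal O(e)$. Each $g$ is a section of $\mathcal A\to\mathbb P^1$. Tangent vectors to $W$ are sections of $g^*\mathcal T$ vanishing at $r+1$ points, and $g^*\mathcal T$ has a summand of degree less than $r$. So $W\times\mathbb P^1\to\mathcal A$ is nowhere submersive. The closure $Y_0$ of its image is therefore a proper subvariety. There are two cases.

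* (a) $Y_0$ does not dominate $X\times\mathbb P^1$. Let $Z$ be a resolution of the closure of its image, and put $B=0$.
* (b) $Y_0\to X\times\mathbb P^1$ is dominant, hence generically finite. Resolve $Y_0$ and compactify it to a smooth projective $Z\to X\times\mathbb P^1$ with simple normal crossing boundary $B$.

In both cases, general members of $W$ lift to distinct sections $\sigma$ of $\pi:Z\to\mathbb P^1$. These sections avoid $B$ and dominate $Z$. The normal bundle of a general one is globally generated, so
$$\dim W\le-K_{Z/\mathbb P^1}\cdot\sigma+N.$$
It remains to show that $K_{Z/\mathbb P^1}+B+(\iota-1)H$ is pseudo-effective.

Let $Y$ be a very general fibre of $\pi$, with its map $h:Y\to X$. It is connected because $\pi$ has a section. We check the hypothesis of Lemma 3.1.

In case (a), $h(Y)$ contains a generic point: a fixed $g$ passes through $x$, so $g(z)$ is generic for all but countably many $z$. Spreading out $h$ shows that it is a general member of a family dominating $X$. Hence $\mathcal N=h^*T_X/T_Y$, of rank $\rho\ge1$, is generically generated by global sections. Wedging with $\rho-1$ general sections and with $\det T_Y$ gives a nonzero map $\mathcal N\to\mathcal O(K_Y+\iota H)$. Compose it with the surjection $h^*\mathcal T\to\mathcal N$.

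In case (b), the map $Y\setminus B\to A^\circ$ is locally a nowhere vanishing lift of $h$ times a meromorphic function with divisor supported on $B$. Its derivative therefore extends to $T_Y(-\log B)\to h^*\mathcal T$, which is generically injective of corank one. Wedging gives a nonzero map $h^*\mathcal T\to\mathcal O(K_Y+B+\iota H)$.

Thus $K_Y+B|_Y+(\iota-1)H$ is pseudo-effective. For $L$ ample on $Z$ and rational $\epsilon>0$, choose a log canonical boundary $\Delta\sim_{\mathbb Q}B+(\iota-1)H+\epsilon L$. Then $K_Z+\Delta$ is big on very general fibres, so $\pi_*\mathcal O(l(K_{Z/\mathbb P^1}+\Delta))\ne0$ for a suitably divisible $l$. This sheaf is weakly positive ([Ca, Thm. 4.13], [Fu, Thm. 1.1]). On $\mathbb P^1$ it therefore has a nonzero section. Let $\epsilon\to0$. ∎

Call $f=Pg\in Q_d$, with $j=\deg P$, **$r$-good** if
$$r+\beta j\le d\qquad\text{and}\qquad H^1(g^*\mathcal T(-1-r-\beta j))=0.$$

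**Corollary 3.3.** *If $r,s\ge1$ and $d\ge C(r+s)$, the points of $Q_d$ that are not $r$-good form a set of dimension less than $\iota d-s$.*

*Proof.* For $j\ge s$ use (2). For $j<s$ we have $r+\beta j\le d$, and Proposition 3.2 bounds the dimension by
$$j+(\iota-1)(d-j)+(N+1)(r+\beta j)+N\le\iota d-d+(N+1)(r+\beta s)+N<\iota d-s.\qquad∎$$

## 4. Interpolation

For a monic polynomial $D$ of degree $r$ with set of roots $S$, let
$$J_D=\{\varphi\in E[z]/D:F(\varphi)\equiv0\bmod D\}.$$
Let $J_D^\circ\subset J_D$ and $Q_d(S)\subset Q_d$ be the open sets of elements that vanish at no point of $S$. The variety $J_D^\circ$ is an iterated affine bundle over $(A^\circ)^S$, of dimension $(N+1)r$. For Zariski open $O\subset X^S$, let $J^\circ_{D,O}$ and $Q_d(S,O)$ be the preimages of $O$.

Write $J_D=\prod_{b\in S}J_{(z-b)^{r_b}}$. The torus $(\mathbb C^*\times\mathbb C^*)^S$ acts by rescaling, in each factor, the vector $\varphi$ and the coordinate $z-b$. A complex on $J_D$ or $J^\circ_{D,O}$ is **admissible** if it becomes equivariant after pullback under multiplication by some unit of $\mathbb C[z]/D$.

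**Theorem 4.1.** *Let $r\ge1$, $s\ge0$ and $d\ge C(r+\beta s)$. Let $\mathcal F$ be an admissible complex of depth $\ge(N+1)r$ on $J^\circ_{D,O}$. Then*
$$R\Gamma(J^\circ_{D,O},\mathcal F)\to R\Gamma(Q_d(S,O),\mathcal F)$$
*is an $s$-equivalence.*

Only the constant sheaf is used in §5. The induction requires the general statement.

### 4.1 Local models

These models are variants of Drinfeld's finite-dimensional models of arc spaces [Dr]. We treat two situations together.

* **I.** $T=\{0\}$, $D_t=D$ and $S_0=S$.
* **II.** $T=\mathbb C$, $D_t(z)=t^rD(z/t)$ and $S_0=\{0\}$.

In both, $D_t=\prod_{b\in S_0}D_{b,t}$ with $D_{b,0}=(z-b)^{r_b}$ and $r_b\ge1$.

Fix integers $j_b\ge0$ for $b\in S_0$, with sum $j$. Fix a locally closed set $O\subset X^{S_0}$ and linear forms $\ell_b$. When $j_b>0$ we require that $\ell_b$ vanishes nowhere on the $b$-th projection of $O$. For $R\ge1$ define
$$\begin{aligned}
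\mathcal Q&=T\times Q_d,\\
\mathcal J^R&=\{(t,\varphi):\varphi\in J_{D_t^R}\},\\
\mathcal Q^\flat&=\{(t,f,(q_b)):f\in Q_d,\ q_b\mid\ell_b(f)\},\\
\mathcal D^R&=\{(t,(q_b,\varphi_b)):\varphi_b\in J_{D_{b,t}^Rq_b^\beta},\ q_b\mid\ell_b(\varphi_b)\},
\end{aligned}$$
where $q_b$ is monic of degree $j_b$. Put $\mathcal J=\mathcal J^1$ and $\mathcal D=\mathcal D^1$. Reduction gives a commutative diagram over $\mathcal J$:
$$\begin{array}{ccccc}
\mathcal Q^\flat&\to&\mathcal D^R&\to&\mathcal D\\
\downarrow&&\downarrow\\
\mathcal Q&\to&\mathcal J^R.
\end{array}$$

Take $R>\beta j$. In each of these five spaces, let $Z$ be the locus where

* $t=0$, and $q_b=(z-b)^{j_b}$ if $q_b$ is present;
* the order of vanishing at each $b$ is exactly $j_b$;
* the first nonzero Taylor coefficients define a point of $O$.

For each arrow, the source $Z$ is open in the preimage of the target $Z$. By Hensel's lemma, $\mathcal Q^\flat\to\mathcal Q$ is a local isomorphism along $Z$, and it identifies the two loci $Z$.

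If a complex on $\mathcal J$ has depth $\ge(N+1)r+a$ and $r\le d$, its pullbacks have depth at least
$$\iota d+a\ \text{ on }\mathcal Q,\qquad (N+1)Rr+a\ \text{ on }\mathcal J^R,\qquad (N+1)(r+\beta j)+a\ \text{ on }\mathcal D.\tag{3}$$
This follows from (D1) and (D3), because each space is cut out of an affine bundle over $\mathcal J$:

| space | rank of the bundle | number of equations |
|---|---|---|
| $\mathcal Q$ | $(n+1)(d-r)$ | $\sum(k_ad-r)$ |
| $\mathcal J^R$ | $(n+1)(R-1)r$ | $c(R-1)r$ |
| $\mathcal D$ | $j+(n+1)\beta j$ | $j+c\beta j$ |

In situation II, call a complex on $\mathcal J$ admissible if it is equivariant for $(t,\varphi(z))\mapsto(\lambda t,\mu\varphi(z/\lambda))$.

**Lemma 4.2.** *If $O$ is open and $\mathcal F$ is admissible on $\mathcal J$, both maps*
$$R\Gamma_Z(\mathcal J^R,\mathcal F)\to R\Gamma_Z(\mathcal D^R,\mathcal F)\leftarrow R\Gamma_Z(\mathcal D,\mathcal F)$$
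*are isomorphisms.*

*Proof.* In situation I, multiplication by a polynomial prime to $D$ is an automorphism of a neighbourhood of $Z$ in each of the three spaces. It preserves $Z$ and commutes with the maps. So we may assume that $\mathcal F$ is equivariant.

Write each component as $\varphi_b=\sum\varphi_{b,i}(z-b)^i$, with $i$ less than the degree of its modulus. Let $\mathbb C^*$ act with weight $1$ on $t$, and with weight $j_b-i$ on the $i$-th coefficients of $\varphi_b$ and $q_b$. All three spaces are invariant. In each, $Z$ is the preimage in $Y^-$ of the open set $Z^0\subset Y^0$ defined by $O$.

The part of $Y^+$ over $Z^0$ is the same in all three spaces. On it $\varphi_b$ has degree exactly $j_b$. Since $k_aj_b$ is less than the degree of the modulus, the congruence for $F(\varphi_b)$ says that $F(\varphi_b)=0$. Moreover $q_b$, if present, is determined by $\varphi_b$. Call this common variety $Y_1$.

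By (E1) and (E2), restriction identifies each of the three complexes with $R\Gamma_{Z^0}(Y_1,\mathcal F)$, compatibly with the maps. ∎

**Lemma 4.3.** *For any complex $\mathcal F$ on $\mathcal J$, the base change map for $i_Z^!\mathcal F$ along $\mathcal Q^\flat\to\mathcal D$ is an isomorphism at every point $w\in Z$ whose polynomial $f_0$ is $r$-good.*

*Proof.* For each zero $b\notin S_0$ of $f_0$, put $D_{b,t}=1$ and $j_b=\operatorname{ord}_bf_0$, and choose $\ell_b$ with $\operatorname{ord}_b\ell_b(f_0)=j_b$. Adding these indices does not change the germ of $\mathcal Q^\flat$, and it multiplies $\mathcal D$ by a further factor. Base change holds for projections. So we may use the enlarged spaces, with $Z$ and $\mathcal F$ pulled back from the old ones.

In this proof put $q=\prod q_b$ and $j=\deg q$. At $w$ we have $f_0=qg$ with $g\in M_{d-j}$.

Let $U=\bigoplus_a\mathbb C[z]_{<k_ad-r-\beta j}$. Let $\mathcal V$ be the scheme of tuples $(t,(q_b),f,u)$ with $f=vz^d+\cdots\in E[z]$, $u\in U$, and
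$$q_b\mid\ell_b(f),\qquad F(f)=D_tq^\beta u.$$
Then $\mathcal Q^\flat=\{u=0\}\subset\mathcal V$. Near $w$, the moduli $D_{b,t}q_b^\beta$ are pairwise coprime, of total degree $r+\beta j\le d$. Hence $\mathcal V\to\mathcal D$ is smooth at $w$.

Both $\mathcal F$ and $Z$ depend only on $t$, the $q_b$, and $f\bmod D_tq$. It therefore suffices to find an isomorphism of analytic germs $\mathcal V\cong\mathcal Q^\flat\times U$ that preserves these data and is the identity on $\mathcal Q^\flat$.

We will find, for each $e\in U$, a polynomial vector $\xi$ of degree $<d-r-j$, with coefficients regular on $\mathcal V$ near $w$, such that
$$dF(f)\,\xi=q^{\beta-1}e.\tag{4}$$
Then $\delta f=D_tq\xi$, $\delta u=e$, $\delta t=\delta q_b=0$ is a vector field on $\mathcal V$ preserving the data. Composing the flows of these fields, for a basis of $U$, gives the required isomorphism.

*Local solutions.* The $F_a$ and the maximal minors of $dF$ have degrees at most $\kappa+1$ and no common projective zero. By Macaulay's bound, their ideal contains all forms of degree greater than $(n+1)\kappa$. Since $c\le\kappa\le N-2$, it contains $\ell^{\beta-1}$ for every linear form $\ell$. By Cramer's rule there is a polynomial matrix $G_\ell$ with
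$$dF\cdot G_\ell\equiv\ell^{\beta-1}I\pmod{F_1,\dots,F_c}.$$
At a zero $b$ of $f_0$, substitute $f$ and take $\ell=\ell_b$. Near $(w,b)$, $\ell_b(f)$ is a unit times $q$, and $q^\beta$ divides $F(f)$. So $dF(f)G_\ell(f)$ is $q^{\beta-1}$ times an invertible matrix. At all other points of $\{w\}\times\mathbb P^1$, $dF(f)$ is surjective. Thus, locally along $\{w\}\times\mathbb P^1$, there is a matrix $G$ with $dF(f)G=q^{\beta-1}I$. In particular (4) is locally solvable.

*Global solutions.* Let $\mathcal K$ be the kernel of
$$dF(f):\mathcal O(d-1-r-j)^{n+1}\to\bigoplus\mathcal O(k_ad-1-r-j)$$
on $\mathcal V\times\mathbb P^1$. The obstruction to solving (4) lies in $R^1\mathrm{pr}_{\mathcal V*}\mathcal K$. This top direct image commutes with base change. By Nakayama's lemma it suffices to show that $H^1(\mathcal K|_{w\times\mathbb P^1})=0$.

The kernel of $dF(f_0)$ is $\mathcal K_0=g^*\mathcal T(-1-r)$. The natural map $\mathcal K|_{w\times\mathbb P^1}\to\mathcal K_0$ is generically an isomorphism. Its image contains $q^{\beta-1}\mathcal K_0$: if $\xi$ extends a local section of $\mathcal K_0$, then $q^{\beta-1}\xi-G\,dF(f)\xi$ lies in $\mathcal K$. Finally,
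$$H^1(q^{\beta-1}\mathcal K_0)=H^1(g^*\mathcal T(-1-r-(\beta-1)j))=0,$$
because $f_0$ is $r$-good. ∎

### 4.2 Proof of Theorem 4.1

We use induction on $s$. For $s=0$, both sides lie in degrees $\ge0$ by (3) and (D4). Let $s\ge1$. Corollary 3.3 and (D4) give:

> (∗) A complex of depth $\ge\iota d$ on a locally closed subset of $Q_d$, whose stalks vanish at all $r$-good points, has no cohomology in degrees $\le s$.

**Step 1: reduction to $O=X^S$.** Replace $\mathcal F$ by its direct image on $J_D$. Its $!$-restriction to the part of $J_D^\circ$ over $X^S\setminus O$ is zero. Apply Lemma 4.3 in situation I with all $j_b=0$, and then (∗). This shows that
$$R\Gamma(Q_d(S),\mathcal F)\to R\Gamma(Q_d(S,O),\mathcal F)$$
is an $s$-equivalence. So we may assume $O=X^S$.

**Step 2: a comparison of cones.** Work in situation II, with $R>\beta s$. Over $t\ne0$, the substitution $\varphi\mapsto t^{-d}\varphi(tz)$ identifies $\mathcal Q\to\mathcal J^R\to\mathcal J$ with the product of $\mathbb C^*$ and $Q_d\to J_{D^R}\to J_D$.

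Let $\mathcal F'$ be the direct image on $\mathcal J$ of the pullback of $\mathcal F$ to $\mathbb C^*\times J_D^\circ$. It has depth $\ge(N+1)r$. It is admissible because $\mathcal F$ is equivariant for scalar multiplication.

Suitable one-parameter subgroups contract $\mathcal J$ and $\mathcal J^R$ to their origins, and $\mathcal Q$ to $(0,vz^d)$. These points all map to the origin of $\mathcal J$. So (E1) gives
$$R\Gamma(\mathcal J^R,\mathcal F')\xrightarrow{\ \sim\ }R\Gamma(\mathcal Q,\mathcal F').$$

Filter both sides by supports, according to whether $t=0$ and to the orders of vanishing at the roots of $D_t$. On the open stratum we obtain the map of the theorem tensored with $H^*(\mathbb C^*)$, since $J^\circ_{D^R}\to J_D^\circ$ is an iterated affine bundle. It suffices to show that every other piece contributes an $(s+1)$-equivalence.

The pieces with $t\ne0$ are products of $\mathbb C^*$ with pieces in situation I. There we write $\mathcal F'$ for the direct image of $\mathcal F$ on $J_D$. So in both situations we must treat the following subsets of $\{t=0\}$:

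* the set where the total order of vanishing along $S_0$ is at least $s$;
* the sets with prescribed orders $(j_b)$ of total $j<s$, except $j=0$ in situation I.

**Step 3: total order at least $s$.** We claim that
$$\dim\{\varphi\in J_{z^L}:z^j\mid\varphi\}\le(N+1)L-\iota j\qquad(0\le j\le L).$$
This is a count of the type used in [Mu]. Use induction on $L$. For $j\ge1$ write $\varphi=z^j\psi$. The set is a cone, and at most $\kappa j$ further homogeneous equations cut out $J_{z^{L-j}}$ from it. Its dimension is therefore at most $(N+1)(L-j)+\kappa j$, as claimed. The case $j=0$ follows from the case $j=1$ and $\dim J^\circ_{z^L}=(N+1)L$.

So our set has dimension at most $(N+1)Rr-\iota s$ in $\mathcal J^R$. In $\mathcal Q$ it is a finite union of copies of $Q_{d-s}$, of dimension $\iota d-\iota s$. By (3), (D2) and (D4), both complexes with supports lie in degrees $\ge\iota s\ge s+1$.

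**Step 4: total order $j<s$.** By Mayer–Vietoris we may restrict to an open set $O\subset X^{S_0}$ on which forms $\ell_b$ as in §4.1 exist. By Lemma 4.2 it suffices to show that
$$R\Gamma_Z(\mathcal D,\mathcal F')\to R\Gamma_Z(\mathcal Q^\flat,\mathcal F')$$
is an $(s+1)$-equivalence.

Write $Z_{\mathcal D}$ and $Z_{\mathcal Q}$ for the two loci, and put $\mathcal G=i^!_{Z_{\mathcal D}}\mathcal F'$. The map factors as
$$R\Gamma(Z_{\mathcal D},\mathcal G)\xrightarrow{\ \alpha\ }R\Gamma(Z_{\mathcal Q},\mathcal G)\xrightarrow{\ \gamma\ }R\Gamma(Z_{\mathcal Q},i^!_{Z_{\mathcal Q}}\mathcal F').$$
If $j=0$, we are in situation II and $\mathcal D=\mathcal J$. Then $\mathcal G=0$ by the definition of $\mathcal F'$, so $\alpha$ is an isomorphism.

Suppose $j\ge1$. Put
$$P=\prod(z-b)^{j_b},\qquad D'=\prod(z-b)^{r_b+(\beta-1)j_b},\qquad r'=\deg D'=r+(\beta-1)j.$$
Multiplication by $P$ identifies $Q_{d-j}(S_0,O)$ with $Z_{\mathcal Q}$. It also embeds $J^\circ_{D',O}$ in $Z_{\mathcal D}$ as the zero set of $\kappa j$ functions. The map $Z_{\mathcal Q}\to Z_{\mathcal D}$ becomes reduction modulo $D'$ followed by this embedding.

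The restriction $\mathcal G'$ of $\mathcal G$ to $J^\circ_{D',O}$ is admissible, since at each $b$ the polynomial $P$ is a unit times $(z-b)^{j_b}$. By (3), (D2) and (D3), its depth is at least
$$(N+1)(r+\beta j)-\kappa j=(N+1)r'+\iota j.$$
After untwisting by a unit, (E1) gives $R\Gamma(Z_{\mathcal D},\mathcal G)=R\Gamma(J^\circ_{D',O},\mathcal G')$, because both spaces contract to $Z^0$.

We have
$$d-j\ge C(r+\beta s-j)=C\bigl(r'+\beta(s-j)\bigr).$$
The induction hypothesis, applied to $\mathcal G'[\iota j]$, shows that $\alpha$ is an $(s-j+\iota j)$-equivalence. In particular it is an $(s+1)$-equivalence. Also, by (3), the pullback of $\mathcal G$ to $Z_{\mathcal Q}$ has depth at least $\iota(d-j)+\iota j=\iota d$.

Thus, for every $j<s$, the map $\gamma$ comes from a morphism of complexes of depth $\ge\iota d$. By Lemma 4.3 this morphism is an isomorphism at $r$-good points. By (D2) and (∗), $\gamma$ is an $(s+1)$-equivalence. This completes the induction. ∎

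## 5. Resolving the discriminant

Fix $m\ge1$ and $d\ge32N^5m$, and write $Q=Q_d$.

Let $\Gamma\supset Q$ be the space of continuous maps $f:\mathbb C\to A$ with $z^{-d}f(z)\to v$ at infinity, with metric $\sup|f-f'|/(1+|z|)^d$. It is a space of sections, with prescribed value at $\infty$, of a bundle over $S^2$ with contractible fibre $A$. Hence $\Gamma$ is weakly contractible.

Let $\Gamma^\circ$ be the set of nowhere vanishing maps, and let $\Sigma=\Gamma\setminus\Gamma^\circ$. The projection $\Gamma^\circ\to\Omega_d^2X$ is a fibration with contractible fibre $\Omega^2\mathbb C^*$. So we may replace $\Omega^2_dX$ by $\Gamma^\circ$.

For finite $S\subset\mathbb C$, let $\Gamma(S)$ be the set of maps with no zero on $S$. Evaluation $\Gamma\to A^S$ is a fibration between weakly contractible spaces, so $\Gamma(S)\to(A^\circ)^S$ is a weak equivalence. We have
$$C\bigl(m+\beta(4m+1)\bigr)\le6\beta Cm\le32N^5m.$$
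Theorem 4.1 for the constant sheaf therefore gives
$$H_i(\Gamma(S),Q(S))=0\qquad(i\le4m,\ |S|\le m).\tag{5}$$

Let $B_m$ be the space of probability measures on $S^2$ supported on at most $m$ points. Moments of degree at most $2m$ embed it in some $\mathbb R^\nu$ as a compact semialgebraic set of dimension at most $3m-1$. Choose a closed ball $\mathbb B\supset B_m$. The truncated resolution of $\Sigma$ is the closed set
$$\Sigma_m=\{(f,\mu)\in\Gamma\times B_m:\operatorname{supp}\mu\subset f^{-1}(0)\}\subset\Sigma\times\mathbb B.$$

For a map $Y\to\Gamma$ and closed sets $W_0\subset W_1\subset\Gamma\times\mathbb R^\nu$, put
$$h_i(Y;W_1,W_0)=H_{i+\nu}\bigl((Y\times\mathbb R^\nu)\setminus W_0,\ (Y\times\mathbb R^\nu)\setminus W_1\bigr),$$
where we remove the preimages. We omit $W_0$ when it is empty. Let $\bar h_i$ be the relative groups of $Q\to\Gamma$, so that there are exact sequences
$$h_i(Q;-)\to h_i(\Gamma;-)\to\bar h_i(-)\to h_{i-1}(Q;-).$$
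The Künneth formula and the weak contractibility of $Q$ and $\Gamma$ give
$$\bar h_i(\Sigma\times\mathbb B)=H_{i-1}(\Gamma^\circ,M_d).\tag{6}$$

**Lemma 5.1.** *$\bar h_i(\Sigma_m)=0$ for $i\le m+1$.*

*Proof.* For compact $K\subset B_m$ put $G_i(K)=\bar h_i(\Sigma_m\cap(\Gamma\times K))$. Singular homology of open sets gives exact sequences
$$G_{i+1}(K\cap K')\to G_i(K\cup K')\to G_i(K)\oplus G_i(K').$$
It also gives $G_i(\bigcap K_l)=\varinjlim G_i(K_l)$ for decreasing sequences.

Consider a single measure $\mu$ with support $S$. If $\infty\in S$, then $G_*(\{\mu\})=0$. Otherwise
$$G_i(\{\mu\})=H_{i-1}\Bigl(\bigcup_{b\in S}\Gamma(\{b\}),\ \bigcup_{b\in S}Q(\{b\})\Bigr).$$
This vanishes for $i\le4m$, by (5) and Mayer–Vietoris.

Triangulate $B_m$. We show by induction on $a$ that $G_i(K)=0$ for $i\le4m-a$, whenever $K$ is a subpolyhedron of dimension at most $a$. By the exact sequence and the induction hypothesis, a nonzero class stays nonzero on some simplex of $K$. It then stays nonzero on a nested sequence of simplices of the iterated barycentric subdivisions. So it is nonzero at their common point, a contradiction. Take $a=3m-1$. ∎

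**Lemma 5.2.** *For $Y=Q$ and for $Y=\Gamma$, we have $h_i(Y;\Sigma\times\mathbb B,\Sigma_m)=0$ when $i\le m+1$.*

*Proof.* First let $Y$ be $Q$ or a Euclidean space, with a map to $\Gamma$ whose values all have finitely many zeros. Let $\pi:W\to Y$ be the preimage of $(\Sigma\times\mathbb B)\setminus\Sigma_m$, and let $\omega_Y$ be the dualizing complex. The homology of an open set is its compactly supported cohomology with coefficients in the dualizing complex. So our group is
$$H_c^{-i}(W,\pi^*\omega_Y)=H_c^{-i}(Y,\omega_Y\otimes\pi_!\mathbf k).$$
Over a map with $l\ge1$ zeros, the fibre of $\pi$ is $\mathbb B$ minus a copy of the $(m-1)$-skeleton of an $(l-1)$-simplex. Its compactly supported cohomology lies in degree $m$, and vanishes if $l\le m$. Hence our group is
$$H_c^{-i-m}(Y,\omega_Y\otimes\mathcal E),\tag{7}$$
where $\mathcal E$ is a sheaf with zero stalks outside the locus $Y_{>m}$ of maps with more than $m$ zeros.

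*The case $Y=Q$.* By (D1) and (D3), $\mathbf k_Q$ has depth $\ge\iota d$. By Verdier duality, on a stratum of complex dimension $\sigma$ of an adapted stratification, $\omega_Q$ lies in degrees $\le-\iota d-\sigma$. Such a stratum contributes to compactly supported cohomology only in degrees $\le\sigma-\iota d$. For strata in $Q_{>m}$ this is at most $-2(m+1)$, by (2). So (7) vanishes for $i\le m+1$.

*Generic Euclidean families.* Call a map $\mathbb R^e\to\Gamma$ *generic* if all its values have finitely many zeros and $(\mathbb R^e)_{>m}$ is semialgebraic of dimension at most $e-2(m+1)$. Since $\omega_{\mathbb R^e}=\mathbf k[e]$, the group (7) again vanishes for $i\le m+1$.

*The case $Y=\Gamma$.* Any class is carried by a map from a finite polyhedral pair to a pair of open subsets of $\Gamma\times\mathbb R^\nu$. Embed the polyhedron in some $\mathbb R^e$. As $\Gamma$ is weakly contractible, the first component of the map extends to $\phi:\mathbb R^e\to\Gamma$, with a constant value in $\Gamma^\circ$ outside a compact set. Sufficiently small homotopies of $\phi$ do not change the class. It therefore suffices to make $\phi$ generic by an arbitrarily small homotopy.

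View $\phi$ as a map $\mathbb R^e\times\mathbb C\to A$. Its zero set is compact. Given $\eta>0$, triangulate $\mathbb R^e\times\mathbb C$ linearly, so finely that the union $P$ of the closed simplices meeting the zero set lies in $\{|\phi|<\eta\}$. On the frontier $P_0$ of $P$ we have $\phi\ne0$.

The link of $A$ is 2-connected. So $\phi/|\phi|$ extends from $P_0$ to the union $P_1$ of $P_0$ and the 3-skeleton of $P$. Let $\Lambda$ be the subcomplex of the barycentric subdivision of $P$ spanned by the barycentres of simplices not in $P_1$. It has codimension at least 4, and $P\setminus\Lambda$ retracts onto $P_1$. Hence the map to the link extends to $P\setminus\Lambda$.

Multiply this extension by a continuous function $P\to[0,\eta]$ that equals $|\phi|$ on $P_0$ and vanishes exactly on $\Lambda$. We obtain a new $\phi$ with zero set $\Lambda$. It is homotopic to the old one, by a homotopy supported in $P$ and taking values there in the contractible set $A\cap\{|y|\le\eta\}$.

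Finally replace $\phi(y,z)$ by $\phi(y+\chi(z)\theta(z),z)$. Here $\chi$ has compact support and equals 1 on the projection of $\Lambda$, and $\theta:\mathbb C\to\mathbb R^e$ is a small real polynomial map of degree at most $e+m$. The new zero set is $\{(y,z):(y+\theta(z),z)\in\Lambda\}$.

The values of $\theta$ at any $l\le e+m+1$ distinct points can be prescribed independently. By a semialgebraic dimension count, for general $\theta$ the set of $y$ with at least $l$ zeros has dimension at most $e+2l-4l=e-2l$. Taking $l=m+1$ and $l=e+1$ shows that the new family is generic. ∎

**Proof of Theorem 1.1.** By Lemma 5.2, $\bar h_i(\Sigma\times\mathbb B,\Sigma_m)=0$ for $i\le m+1$. Lemma 5.1, the exact sequence of a triple and (6) now give
$$H_i(\Omega_d^2X,M_d;\mathbb F_p)=0\qquad(i\le m)$$
for every prime $p$. The variety $M_d$ has finitely generated homology groups. So does $\Omega^2_dX\simeq\Omega^2A^\circ$, which is a connected H-space with finitely generated homotopy groups. The integral statement follows from the universal coefficient theorem.

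Suppose $\iota\ge4$. By (2), $Q\setminus M_d$ has codimension at least 3. Removing a closed subvariety of codimension at least 3 from a local complete intersection does not change the fundamental group, since its rectified homotopical depth equals its dimension [HL]. Hence $M_d$ is simply connected. Either $N\ge4$ or $X=\mathbb P^3$, so $\pi_1(\Omega_d^2X)=\pi_3(A^\circ)=0$. The relative Hurewicz theorem completes the proof. ∎

## 6. Index two

**Proof of Proposition 1.2.** The lines through $x$ are cut out in $\mathbb P^{n-1}$ by equations of degrees $1,\dots,k_a$ for each $a$. There are $n-1$ such equations. As $x$ is generic, these lines are free, so they form a reduced finite scheme. By Bézout's theorem there are $\prod k_a!\ge2$ of them.

The based maps of degree $d$ into one such line form a closed irreducible subvariety of $M_d$ of dimension $2d$. Since $M_d$ is smooth of pure dimension $2d$, this subvariety is a connected component. Distinct lines give distinct components. On the other hand $\pi_2(X)=\mathbb Z$ by the Lefschetz theorem, so $\Omega^2_dX$ is connected. ∎
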